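\documentclass{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\valA}{{\sf val}_{\forall}}
\newcommand{\valR}{{\sf val}_{\sf R}}
\newcommand{\sat}{{\sf sat}}
\newcommand{\Enc}{{\sf Enc}}
\newcommand{\bias}{{\sf bias}}
\newcommand{\sgn}{{\sf sgn}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\MAT}{\mathsf{MATIME}(n^{O(\log n)})}

\title{Optimal Probabilistically Checkable Debates for PSPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
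We show that PSPACE has probabilistically checkable debates with $3$ queries, constant alphabet size, perfect completeness and arbitrarily small soundness error, even if one of the debaters merely tosses coins. With $2$ queries, the threshold for the soundness error is exactly $1/2$, unless $\NP=\PSPACE$. This determines the optimal error, for every number of queries, in the theorems of [Condon, Feigenbaum, Lund, Shor, CJTCS 1995 and SICOMP 1997].

We deduce that for every $k\ge 4$ it is PSPACE-hard to beat a random assignment for stochastic Max-E$k$-SAT and Max-E$k$-LIN. Unlike in the case of NP, this fails for $k=3$, unless PSPACE has quasi-polynomial Merlin--Arthur proofs. Under the same assumption, the threshold for PSPACE-hardness of almost satisfiable stochastic E$3$-LIN is exactly $3/4$.

Our debates have two ingredients. The first is an interactive proof that stays sound when the prover rigs almost all of the rounds. The second is the low-soundness decodable PCP of [Gur, Minzer, Weissenberg, Zheng, 2025], which we use to commit the prover to a short list of transcripts before each coin toss.
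\end{abstract}

\section{Introduction}
Many problems of planning against an adversary, or under uncertainty, are PSPACE-complete~\cite{Pap}. Probabilistically checkable debates, introduced by Condon, Feigenbaum, Lund and Shor~\cite{CFLS95,CFLS97}, do for such problems what PCPs do for optimization problems in NP. Two players take turns writing symbols, and a verifier decides who won after reading a constant number of them. We describe debates in the language of constraint satisfaction.

\begin{definition}\label{def:debate}
A $q$-query debate $\Psi$ consists of an ordered list of variables with finite alphabets, each belonging to the \emph{prover} or to the \emph{opponent}, and a distribution over constraints on at most $q$ variables each. Let $\sat(x,y)$ be the weight of the constraints that hold when the prover's variables are set to $x$ and the opponent's to $y$. A \emph{strategy} is a map $y\mapsto x(y)$ in which each variable of the prover depends only on the opponent's variables that precede it. The \emph{adversarial value} and the \emph{stochastic value} of $\Psi$ are
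\[
\valA(\Psi)=\max_{x(\cdot)}\min_y\ \sat(x(y),y),
\qquad
\valR(\Psi)=\max_{x(\cdot)}\E_y\big[\sat(x(y),y)\big],
\]
where in the expectation $y$ is uniformly random.
\end{definition}

We refer to the opponent's variables as \emph{coins}. Reading a coin counts as a query. We say that a class of debates is \emph{$(c,s)$-hard} if it is PSPACE-hard, given $\Psi$ in the class, to distinguish between the following cases.
\begin{enumerate}
\item {\bf Completeness:} $\valA(\Psi)\ge c$.
\item {\bf Soundness:} $\valR(\Psi)\le s$.
\end{enumerate}
Since $\valA\le\valR$, this gives the gap $c$ versus $s$ for each of the two values separately.

\subsection{Debates and Their Soundness Error}
\paragraph{Earlier work.}
Condon et al.\ proved that a gap of $1$ versus $1-\gamma$ is PSPACE-hard for some constant $\gamma>0$, both for the adversarial value~\cite{CFLS95} and for the stochastic value~\cite{CFLS97}. They concluded that the maximization versions of quantified and stochastic satisfiability are PSPACE-hard to approximate within some constant factor. Analogous theorems hold for the polynomial hierarchy~\cite{KL,HRT}, for AM~\cite{DruAM}, and for interactive proofs with any given number of rounds~\cite{ACY}. Drucker~\cite{Dru} reduced the length of adversarial debates, and the stochastic theorem underlies the hardness of approximating optimal online matching policies~\cite{PPSW}.

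The gaps in these inapproximability results are small constants. For NP, the corresponding constant of the PCP theorem was superseded long ago. Raz~\cite{Raz} obtained arbitrarily small error with $2$ queries, and H\aa stad~\cite{Has} showed that for every $k\ge3$ it is NP-hard to beat a random assignment for Max-E$k$-SAT and Max-E$k$-LIN. These theorems apply to debates without coins, but they only give NP-hardness. They leave open, for instance, that an algorithm with a SAT oracle approximates stochastic satisfiability within $0.99$. We are thus led to ask:
\begin{center}
\emph{What is the smallest soundness error of $q$-query debates for PSPACE?\\
Is it PSPACE-hard to beat a random assignment?}
\end{center}
As far as we know, both questions were open. The result closest in spirit is that of Hirahara and Ohsaka~\cite{HO}, who obtain optimal PSPACE-hardness for CSP reconfiguration, a problem with a single player.

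\paragraph{The obstacle.}
Parallel repetition replaces variables by overlapping tuples of variables, and independent coins will not be consistent on the overlaps. There is also a more basic difficulty. If the constraints that read no coin have noticeable weight, then an assignment satisfying them is an NP witness that the value is noticeable. Hence, in a debate with small error, almost every constraint must read a coin. The remaining queries must verify the prover's reasoning, and must also verify that the prover did not revise it after seeing that coin.

\subsection{Main Results}
\subsubsection{Debates with Optimal Soundness Error}
Our first result says that two further queries are enough for both tasks.

\begin{theorem}\label{thm:three}
For all $\eps>0$, the class of $3$-query debates with alphabet size $O_\eps(1)$ is $(1,\eps)$-hard.
\end{theorem}

The number of queries is optimal unless $\NP=\PSPACE$. In fact, we can locate the threshold for $2$ queries.

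\begin{theorem}\label{thm:two}
For all $\eps>0$, the class of $2$-query debates with alphabet size $O_\eps(1)$ is $(1,\frac12+\eps)$-hard. For every $s<\frac12$ and every constant alphabet size, distinguishing $2$-query debates of value $1$ from those of value at most $s$ is in $\NP$, for either notion of value.
\end{theorem}

\subsubsection{Beating a Random Assignment}
An E$k$-LIN debate has Boolean variables, and each constraint prescribes the parity of $k$ distinct variables. In an E$k$-SAT debate, each constraint is a clause on $k$ distinct variables.

\begin{theorem}\label{thm:four}
For all $k\ge4$ and $\eps>0$, E$k$-LIN is $(1-\eps,\frac12+\eps)$-hard and E$k$-SAT is $(1-\eps,1-2^{-k}+\eps)$-hard.
\end{theorem}

Random play shows that $\valR$ is always at least $\frac12$ in the first case and at least $1-2^{-k}$ in the second, so these bounds are tight. One might expect the theorem to extend to $k=3$, as H\aa stad's does. We show that it does not. Below, $\MAT$ is the class of promise problems with Merlin--Arthur proofs that are verifiable in time $n^{O(\log n)}$.

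\begin{theorem}\label{thm:3lin}
For all $\eps>0$, E$3$-LIN is $(1-\eps,\frac34+\eps)$-hard. For every $s<\frac34$ there is $\eps>0$ such that distinguishing $\valR\ge1-\eps$ from $\valR\le s$ for E$3$-LIN is in $\MAT$.
\end{theorem}

\begin{theorem}\label{thm:3sat}
For all $\eps>0$, E$3$-SAT is $(1-\eps,\frac{15}{16}+\eps)$-hard. Distinguishing $\valR\ge0.998$ from $\valR\le\frac78+10^{-5}$ for E$3$-SAT is in $\MAT$.
\end{theorem}

Thus, almost satisfiable stochastic E$3$-LIN has two transitions: it becomes NP-hard at soundness $\frac12$ by~\cite{Has}, and PSPACE-hard at soundness $\frac34$. For E$3$-SAT, a gap problem with $s/c\le\frac78+10^{-5}$ is covered by Theorem~\ref{thm:3sat} if $c\ge0.998$, and otherwise it is trivial because $s<\frac78$. This gives the following answer to the second question.

\begin{corollary}
Assume that $\PSPACE\not\subseteq\MAT$, and let $k\ge3$. Stochastic Max-E$k$-SAT has PSPACE-hard gap problems with ratio arbitrarily close to $1-2^{-k}$ if and only if $k\ge4$.
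\end{corollary}

\subsection{Techniques in our Debate Construction}
We build on an idea of Gur, Minzer, Weissenberg and Zheng~\cite{GMWZ}. They construct a $2$-query decodable PCP (dPCP, a notion from~\cite{MR,DH}) with constant alphabet size, in which any proof is explained by a short list of valid words. Combining it with a code of distance close to $1$, which tells the members of the list apart, they compare the proof with a trusted string using one more query. They apply this to PCPs of proximity and to relaxed locally decodable codes. In our setting the trusted string is the sequence of coins, and the new issue is the \emph{time} at which the list is determined.

\paragraph{Committing before each toss.}
As in~\cite{CFLS95,CFLS97}, in every round the prover writes down the entire transcript so far, here that of an interactive proof. We have it write one side of a dPCP for this transcript. This fixes a short list of valid transcripts before the next coins are tossed.

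\paragraph{Comparing rounds.}
Checking a dPCP, comparing it with an earlier round, and reading a coin would take $4$ queries. To save one, we place \emph{summary} variables at the end of the debate. A summary holds local views of the dPCPs of many rounds, and its alphabet forces these views to agree on fingerprints of their common prefixes. The verifier compares the summary with just one of these rounds, and with that round's coins. Since the summary does not know which round will be picked, it can succeed with noticeable probability only by agreeing with several of them.

A complication is that the dPCP is sound only if its local views do not depend on the index being decoded, whereas this index specifies the rounds being compared. We therefore put many indices into each summary, and arrange its rounds in a grid with one direction per index. Each view is then tested on all of the indices.

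\paragraph{Rigged rounds.}
A prover that passes this test with probability $\eps$ has used the true coins in only a small fraction of the rounds. The usual protocol for PSPACE~\cite{Sha,Shen} is broken by a single rigged round. We modify it so that claims are never discarded, and all pending claims are challenged again in every round. A false statement then needs luck in almost every round.

\paragraph{Boolean alphabets.}
Theorem~\ref{thm:four} follows by adding one coin to H\aa stad's $3$-bit test. The Fourier analysis leads to \emph{sums} of predictions of the coins, so we prove soundness against such sums from the outset.

\subsection{Techniques in our Upper Bounds}
For Theorems~\ref{thm:3lin} and~\ref{thm:3sat} we show that good strategies can be replaced by reasonably good strategies with short descriptions. A constraint reads few coins, so a strategy loses little if it is fed slightly noisy coins. The first and second moments of the resulting moves are then close to polynomials of logarithmic degree in the coins, as in the low-degree method of learning theory~\cite{LMN}. Given these polynomials, hyperplane rounding~\cite{GW} can be carried out online using the Cholesky decomposition. This handles constraints with at most two variables of the prover. The others read no coin, so a fixed assignment handles them.

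\subsection{Discussion and Open Problems}
We do not determine the threshold for stochastic E$3$-SAT, which lies between $\frac78+10^{-5}$ and $\frac{15}{16}$. Our upper bounds for three Boolean queries use the randomness of the opponent, and we do not know whether they hold for $\valA$. We also leave open whether the E$k$-SAT part of Theorem~\ref{thm:four} holds with perfect completeness. Finally, our debates have polynomial length, with an exponent that depends on $\eps$. It would be interesting to combine small error with the short length achieved in~\cite{Dru}.

\section{Preliminaries}
\paragraph{Notations.}
We write $[n]=\{1,\ldots,n\}$ and identify $\Z_T$ with $[T]$, so residues can be compared by size. For $c\in\F_2^\beta$ let $\bias(c)=\E_{o\in[\beta]}(-1)^{c_o}$. For a map $\pi$ and a subset $S$ of its domain, $\pi^\oplus(S)$ is the set of points with an odd number of preimages in $S$. A \emph{$k$-sum} from a set $Z$ of vectors is a sum of at most $k$ of its elements. The empty sum is allowed, and there are at most $(|Z|+1)^k$ such sums. Weights are rational, and error parameters are small rational constants. By averaging, private randomness does not help the prover in the definition of $\valR$.

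\subsection{Codes and Decodable PCPs}
\begin{fact}[e.g.,~\cite{GI}]\label{fact:code}
For all $\eta>0$ there are an alphabet $\Gamma$ and polynomial-time computable maps $\Enc\colon\{0,1\}^n\to\Gamma^M$, $M\le{\sf poly}(n)$, such that the encodings of distinct messages agree on at most $\eta M$ coordinates. A message can be recovered from its encoding in polynomial time.
\end{fact}

\begin{theorem}[{\cite[Theorem 3.12]{GMWZ}}]\label{thm:dpcp}
For all $\delta>0$ there is $L_0\in\mathbb N$ such that the following holds for every fixed alphabet $\Sigma_0$. Given a circuit deciding a language $\mathcal L\subseteq\Sigma_0^{I}$, one can construct in polynomial time sets $A,B$, alphabets $\Sigma_A,\Sigma_B$ of size $O_{\delta,|\Sigma_0|}(1)$, a distribution $\mathcal Q$ over $I\times A\times B$ whose marginal on $I$ is uniform, constraints $\Phi_{a,b}\colon\Sigma_A\times\Sigma_B\to\{0,1\}$ and decoders $D_t\colon A\times\Sigma_A\to\Sigma_0$, with these properties.
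\begin{itemize}
\item {\bf Completeness.} For each $w\in\mathcal L$ there are tables $T_A\colon A\to\Sigma_A$ and $T_B\colon B\to\Sigma_B$ such that $\Phi_{a,b}(T_A[a],T_B[b])=1$ and $D_t(a,T_A[a])=w_t$ for all $(t,a,b)$ in the support of $\mathcal Q$.
\item {\bf List-decoding soundness.} For each table $T_A$ there is a list $\Lambda\subseteq\mathcal L$ of size at most $L_0$ such that for all $T_B$,
\[
\Pr_{(t,a,b)\sim\mathcal Q}\big[\Phi_{a,b}(T_A[a],T_B[b])=1\ \land\ D_t(a,T_A[a])\notin\{w_t:w\in\Lambda\}\big]\le\delta .
\]
\end{itemize}
\end{theorem}

It is important for us that the list depends on $T_A$ alone, and that $L_0$ does not depend on $\Sigma_0$.

\subsection{Arithmetization}
We reduce from the truth of quantified Boolean formulas (QBFs). The next fact is obtained by arithmetizing the formula and applying the quantifiers one at a time, linearizing every variable in between.

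\begin{fact}[\cite{Sha,Shen}]\label{fact:arith}
For a QBF $\varphi$ with $\nu$ variables there are efficiently computable $K,d\le{\sf poly}(|\varphi|)$ such that over every finite field $\F$ there are $\nu$-variate polynomials $f_0,\ldots,f_K$ of total degree at most $d$ as follows. The polynomial $f_0$ is the constant $1$ if $\varphi$ is true, and $0$ otherwise. The polynomial $f_K$ can be evaluated in polynomial time. For $j<K$,
\[
f_j(z)=H_j\big(z,f_{j+1}(z^0),f_{j+1}(z^1)\big),
\]
where $H_j$ is computable in polynomial time, and $z^0,z^1$ are obtained from $z$ by setting one coordinate, determined by $j$, to $0$ and to $1$.
\end{fact}

\subsection{Gaussians}
\begin{fact}[Sheppard's formula]\label{fact:shep}
If $g,g'$ are centered jointly Gaussian variables with correlation $\rho$, then $\E[\sgn(g)\sgn(g')]=\frac2\pi\arcsin\rho$. In particular, if $\rho\ge1-2q$ then their signs differ with probability at most $\sqrt q$.
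\end{fact}

\section{An Interactive Proof that Tolerates Rigged Rounds}
Consider protocols with $T$ rounds, where in round $r$ the prover sends a message $m_r$ and then receives a challenge $\rho_r\in\F_2^\ell$. A \emph{transcript} of length $|g|=s\in[T]$ is a sequence $g=(m_1,\rho_1,\ldots,\rho_{s-1},m_s)$. We write $g_{\le r}$ for its prefix ending with $m_r$, and $\rho_r(g)$ for its $r$th challenge, which is defined for $r<|g|$.

\begin{lemma}\label{lem:ip}
Let $\varphi,K,d$ be as in Fact~\ref{fact:arith}, and let $T$ and $\ell$ satisfy $2T\le2^\ell\le{\sf poly}(|\varphi|)$. There is a set of \emph{valid} transcripts of polynomial bit length, closed under prefixes and decidable in polynomial time, with the following properties.
\begin{itemize}
\item {\bf Completeness.} If $\varphi$ is true, there is a prover whose transcripts are valid for every sequence of challenges.
\item {\bf Soundness.} If $\varphi$ is false, one can assign to each valid $g$ a set $Z(g)\subseteq\F_2^\ell$ of size at most $2Td$, so that every valid $h$ has at most $K$ rounds $r<|h|$ with $\rho_r(h)\notin Z(h_{\le r})$.
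\end{itemize}
\end{lemma}

We think of $Z(g)$ as the lucky challenges following $g$. The point of the lemma is that $K$ does not depend on $T$.

\begin{proof}
Identify $\F_2^\ell$ with the field $\F$ of size $2^\ell$, and fix distinct $e_1,\ldots,e_{2T}\in\F$. A \emph{claim at level $j$} is a pair $(z,v)\in\F^\nu\times\F$, and it is true if $f_j(z)=v$. Initially there is one claim, $(0,1)$ at level $0$. Each round adds at most one claim to each of the levels $1,\ldots,K$, and claims are never removed.

In a round, we do the following for every non-empty level $j<K$, merging its claims along a curve as in~\cite{LFKN}. Let $(z_1,v_1),\ldots,(z_n,v_n)$ be these claims, so $n\le T$. Let $\gamma_j\colon\F\to\F^\nu$ be the curve of degree less than $2n$ with $\gamma_j(e_{2i-1})=z_i^0$ and $\gamma_j(e_{2i})=z_i^1$. The message contains a univariate polynomial $q_j$ of degree at most $2Td$, which must satisfy
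\begin{equation}\label{eq:check}
v_i=H_j\big(z_i,q_j(e_{2i-1}),q_j(e_{2i})\big)\qquad\text{for all }i\in[n].
\end{equation}
When the challenge $\rho$ arrives, the claim $(\gamma_j(\rho),q_j(\rho))$ is added to level $j+1$. A transcript is valid if all of its messages satisfy~\eqref{eq:check} and all of its claims at level $K$ are true.

\paragraph{Completeness.} If $\varphi$ is true and the prover always sends $q_j=f_{j+1}\circ\gamma_j$, then all claims are true and~\eqref{eq:check} holds.

\paragraph{Soundness.} Suppose $\varphi$ is false, so the initial claim is false. For a valid $g$, let $j(g)<K$ be the highest level at which $g$ has a false claim. For $j=j(g)$, the polynomial $q_j$ in the last message of $g$ differs from $f_{j+1}\circ\gamma_j$, since otherwise~\eqref{eq:check} would make every claim at level $j$ true. Let $Z(g)$ be the set of at most $2Td$ points where these two polynomials agree. For a valid $h$, the sequence $j(h_{\le r})$ is non-decreasing in $r$, and it increases whenever $\rho_r(h)\notin Z(h_{\le r})$. Hence this happens at most $K$ times.
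\end{proof}

\section{The Outer Debate}
In this section we construct the object from which all of our hardness results follow.

\begin{definition}
An \emph{outer debate} has three kinds of variables. The prover has \emph{round variables} $v$ with alphabet $\Sigma_A$, which are interleaved with \emph{coin blocks} taking values in $\F_2^\beta$. After all of these come the prover's \emph{summaries} $u$, each with a (possibly empty) set of labels $\Sigma_u$. There is a distribution over \emph{tests}. A test $e$ specifies a summary $u$, a round variable $v$, a coin block $y_e$, and maps $\pi_e\colon\Sigma_u\to\Sigma_A$ and $\psi_e\colon\Sigma_u\to\F_2^\beta$. It is \emph{satisfied} if $u$ has a label $\alpha$ such that $\pi_e(\alpha)$ is the value of $v$ and $\psi_e(\alpha)=y_e$.

A \emph{$k$-strategy} assigns sets $R_v\subseteq\Sigma_A$ and $S_u\subseteq\Sigma_u$ of size at most $k$, each as a function of the preceding coins. It \emph{$\eps$-wins} the test $e$ if
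\[
\pi_e^\oplus(S_u)\subseteq R_v
\qquad\text{and}\qquad
\Big|\bias\Big(y_e+\sum_{\alpha\in S_u}\psi_e(\alpha)\Big)\Big|>\eps .
\]
\end{definition}

\begin{theorem}\label{thm:outer}
For all $\eps>0$ and $k\in\mathbb N$ there is a polynomial-time algorithm that maps a QBF $\varphi$ to an outer debate with the following properties.
\begin{itemize}
\item {\bf Alphabet size.} $\beta$, $|\Sigma_A|$ and all $|\Sigma_u|$ are $O_{\eps,k}(1)$.
\item {\bf Completeness.} If $\varphi$ is true, some strategy satisfies all tests for all values of the coins.
\item {\bf Soundness.} If $\varphi$ is false, every $k$-strategy $\eps$-wins with probability at most $\eps$, over uniform coins and a random test.
\end{itemize}
\end{theorem}

\subsection{The Construction}
\paragraph{Parameters.}
Let $\delta=\eps/(10k^2)$, let $L_0$ be given by Theorem~\ref{thm:dpcp} for $\delta$, and set
\[
L=kL_0,\qquad m=\Big\lceil\frac{10k^2}{\eps}\Big\rceil,\qquad
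\eta=\frac{\eps}{10\,\big(m^2L^2+m(mL+1)^k\big)} .
\]
Choose $\beta$ with $2\exp(-\beta\eps^2/2)\le\eta/2$. All of these are constants. With $K,d$ as in Fact~\ref{fact:arith}, let $T=\lceil10m^2(LK+1)/\eps\rceil$, and choose $P=O(\log|\varphi|)$ such that $2^{\beta P}\ge2T$ and
\begin{equation}\label{eq:P}
T\,(2TdL+1)^k\exp(-\eta^2P/2)\le\eps/10 .
\end{equation}
We apply Lemma~\ref{lem:ip} with $\ell=\beta P$, and view a string $\rho\in\F_2^\ell$ as $P$ blocks $\rho[1],\ldots,\rho[P]\in\F_2^\beta$. We represent transcripts by bit strings of one common length, and take $\Enc$, with blocklength $M$, from Fact~\ref{fact:code} with parameter $\eta$.

\paragraph{The language.}
Let $I=\Z_T^m\times[P]\times[M]$. With each valid transcript $g$ we associate a word $W(g)$ indexed by $I$. Its symbol at $t=(\Delta,p,\xi)$ has the following parts.
\begin{itemize}
\item {\bf Fingerprint.} This is $\Enc(g)_\xi$.
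\item {\bf Records.} There is a record for each ordered pair $(i,i')$ of distinct elements of $[m]$. Let $r\in[T]$ satisfy $r\equiv|g|+\Delta_i-\Delta_{i'}\pmod T$. The record is $\big(\Enc(g_{\le r})_\xi,\ \rho_r(g)[p]\big)$ if $r<|g|$, and $\bot$ otherwise.
\end{itemize}
These symbols come from an alphabet $\Sigma_0$ of constant size. The language $\mathcal L=\{W(g):g\text{ valid}\}$ is decidable in polynomial time: recover $g$ from the fingerprints, check that it is valid, and recompute $W(g)$. We apply Theorem~\ref{thm:dpcp} to $\mathcal L$ and $\delta$, keep its notation, and set $N=\lceil|\Sigma_B|^2/\delta^2\rceil$.

\paragraph{The rounds.}
For $s=1,\ldots,T$, the prover sets the round variables $(s,a)$ for all $a\in A$. Then the opponent sets a string $y_s\in\F_2^\ell$, which consists of $P$ coin blocks.

\paragraph{The summaries.}
Sample $b$ from its marginal under $\mathcal Q$, then $N$ independent pairs $(t_j,a_j)$ from $\mathcal Q$ conditioned on $b$, and finally an independent uniform $s_0\in\Z_T$. There is a summary $u=(b,(t_j,a_j)_{j\in[N]},s_0)$ for each possible outcome. Writing $t_j=(\Delta^j,p_j,\xi_j)$, we associate with each grid point $x\in[m]^N$ the round
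\[
s(x)=s_0+\sum_{j=1}^N\Delta^j_{x_j}\pmod T .
\]
A label of $u$ consists of symbols $\tau_x\in\Sigma_B$, $\sigma_{x,j}\in\Sigma_A$ and $c_{x,j}\in\F_2^\beta$, for all $x\in[m]^N$ and $j\in[N]$, subject to two conditions.
\begin{enumerate}
\item[(L1)] $\Phi_{a_j,b}(\sigma_{x,j},\tau_x)=1$ for all $x$ and $j$.
\item[(L2)] Suppose $x$ and $x'$ differ only in coordinate $j$, and $s(x)<s(x')$. Then the record $(x_j,x'_j)$ of $D_{t_j}(a_j,\sigma_{x',j})$ is the pair consisting of the fingerprint of $D_{t_j}(a_j,\sigma_{x,j})$ and of $c_{x,j}$.
\end{enumerate}
Holding a label for $b$ together with labels for many of its neighbors is the side-flipping step of~\cite{MR,DH}, which is also used in~\cite[Section 8]{GMWZ}.

\paragraph{The tests.}
Sample $u$ as above, and $x\in[m]^N$ and $j\in[N]$ uniformly. The test $e=(u,x,j)$ has round variable $(s(x),a_j)$ and coin block $y_{s(x)}[p_j]$. The map $\pi_e$ outputs the part $\sigma_{x,j}$ of a label, and $\psi_e$ outputs the part $c_{x,j}$.

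\subsection{Proof of Theorem~\ref{thm:outer}: Size and Completeness}
\paragraph{Size.} Since $m$ and $N$ are constants, there are polynomially many variables and tests, their weights are computable in polynomial time, and each summary has a constant number of labels.

\paragraph{Completeness.} Run the prover of Lemma~\ref{lem:ip} with the challenges $y_1,y_2,\ldots$, and let $g_s$ be its transcript of length $s$. Let $T_A^s,T_B^s$ be the tables given by Theorem~\ref{thm:dpcp} for $W(g_s)$. They depend only on $y_1,\ldots,y_{s-1}$, so we may assign $T_A^s[a]$ to the variable $(s,a)$. For a summary, take
\[
\tau_x=T_B^{s(x)}[b],\qquad\sigma_{x,j}=T_A^{s(x)}[a_j],\qquad c_{x,j}=y_{s(x)}[p_j].
\]
Then (L1) holds, and $\sigma_{x,j}$ decodes to $W(g_{s(x)})_{t_j}$. In (L2) we have $s(x)\equiv s(x')+\Delta^j_{x_j}-\Delta^j_{x'_j}$, so the record in question refers to round $s(x)$ of $g_{s(x')}$. It therefore equals $(\Enc(g_{s(x)})_{\xi_j},y_{s(x)}[p_j])$, as required. All tests are satisfied.

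\subsection{Proof of Theorem~\ref{thm:outer}: Soundness}
Suppose $\varphi$ is false and fix a $k$-strategy. We exclude four events of small probability, and then show that the test is not won outside of them.

\paragraph{The lists.}
For each $s$, choose $k$ tables $A\to\Sigma_A$ whose values at $a$ cover $R_{(s,a)}$, for all $a$. Theorem~\ref{thm:dpcp} gives a list for each of these tables. Let $\Lambda_s$ be the set of valid transcripts $g$ such that $W(g)$ is in one of the lists, and let $Z_s=\bigcup_{g\in\Lambda_s}Z(g)$. As $W$ is injective, $|\Lambda_s|\le L$ and $|Z_s|\le2TdL$. Both sets are functions of $y_1,\ldots,y_{s-1}$.

\paragraph{Atypical coins.}
Call the coins \emph{typical} if for every $s$ and every $k$-sum $z$ from $Z_s$, at most $\eta P$ indices $p$ satisfy $|\bias(y_s[p]+z[p])|>\eps$. Fix $y_1,\ldots,y_{s-1}$ and $z$. The blocks of $y_s+z$ are independent and uniform, so by Hoeffding's inequality each has absolute bias above $\eps$ with probability at most $\eta/2$. By Hoeffding's inequality again, more than $\eta P$ of them do so with probability at most $\exp(-\eta^2P/2)$. By~\eqref{eq:P}, the coins are atypical with probability at most $\eps/10$. From now on we fix typical coins, which fixes all of the sets $R_v,S_u,\Lambda_s$.

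\paragraph{Decoding failures.}
Say that a label $\alpha\in S_u$ is \emph{explained} at the test $e=(u,x,j)$ if
\[
D_{t_j}(a_j,\pi_e(\alpha))=W(g)_{t_j}\quad\text{for some }g\in\Lambda_{s(x)} .
\]
A \emph{decoding failure} occurs at $e$ if some $\alpha\in S_u$ has $\pi_e(\alpha)\in R_{(s(x),a_j)}$ and is not explained at $e$.

Fix $x$. Because $s_0$ is uniform, $s(x)$ is independent of $b$ and the pairs $(t_j,a_j)$. Condition on $s(x)=s$, and let $T_A$ be one of the $k$ tables of round $s$. Say that a pair $(t,a)$ is \emph{wrong} for $(b,\tau)$ if $\Phi_{a,b}(T_A[a],\tau)=1$ and $D_t(a,T_A[a])\notin\{W(g)_t:g\in\Lambda_s\}$. Let $w(b,\tau)$ be the probability of this under $\mathcal Q$ conditioned on $b$, and let $\widehat w(u,\tau)$ be the fraction of $j\in[N]$ such that $(t_j,a_j)$ is wrong for $(b,\tau)$.

List-decoding soundness, applied to the table $T_B$ that picks the worst $\tau$ for each $b$, gives $\E_b\max_\tau w(b,\tau)\le\delta$. For each $b$ and $\tau$, the expectation of $|\widehat w(u,\tau)-w(b,\tau)|$ is at most $1/\sqrt N$. Hence
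\[
\E_u\max_\tau\widehat w(u,\tau)\le\delta+|\Sigma_B|/\sqrt N\le2\delta .
\]
If a label has $\sigma_{x,j}=T_A[a_j]$ and is not explained at $(u,x,j)$, then by (L1) the pair $(t_j,a_j)$ is wrong for $(b,\tau_x)$. The symbol $\tau_x$ does not depend on $j$. Summing over the $k$ tables and the at most $k$ labels, a decoding failure has probability at most $2k^2\delta=\eps/5$.

\paragraph{Bad lines.}
A \emph{line} is a choice of $u$, $j$, and all coordinates of $x$ other than $x_j$. A random test is a random line together with a uniform \emph{position} $i=x_j\in[m]$. Given a line, write $t=t_j=(\Delta,p,\xi)$, and let $s_i$ be the round at position $i$. Then $s_i\equiv s'+\Delta_i$, where $s'$ is uniform and independent of the uniform index $t$. Thus $(s_1,\ldots,s_m,p,\xi)$ is uniformly distributed.

For distinct positions $i,i'$ and $h\in\Lambda_{s_{i'}}$, let $r=r(i,i',h)\in[T]$ satisfy $r\equiv|h|+s_i-s_{i'}\pmod T$. This is the round to which the record $(i,i')$ of $W(h)_t$ refers. Call the triple $(i,i',h)$ \emph{active} if $r<|h|$, and set
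\[
Y_i=Z_{s_i}\cap\big\{\rho_{r(i,i',h)}(h):(i,i',h)\text{ is active}\big\}.
\]
The active triples and the sets $Y_i$ are determined by $s_1,\ldots,s_m$, and $|Y_i|\le mL$. A line is \emph{bad} if one of the following holds.
\begin{enumerate}
\item[(a)] Two of the rounds $s_i$ coincide. This has probability at most $m^2/T$.
\item[(b)] Some active triple has $\rho_r(h)\notin Z(h_{\le r})$. Given $s_{i'}$ and $h$, the round $r$ is uniform, so by Lemma~\ref{lem:ip} this has probability at most $m^2LK/T$.
\item[(c)] For some active triple and some $g\in\Lambda_{s_i}$ we have $g\ne h_{\le r}$ and $\Enc(g)_\xi=\Enc(h_{\le r})_\xi$. Over the choice of $\xi$, this has probability at most $m^2L^2\eta$.
\item[(d)] For some $i$ and some $k$-sum $z$ from $Y_i$ we have $|\bias(y_{s_i}[p]+z[p])|>\eps$. Since the coins are typical, over the choice of $p$ this has probability at most $m(mL+1)^k\eta$.
\end{enumerate}
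By the choice of $T$ and $\eta$, a line is bad with probability at most $\eps/5$.

\paragraph{Exceptional positions.}
Fix a line that is not bad, and order its positions by their rounds. Let $\sigma_i(\alpha)$ and $c_i(\alpha)$ denote $\pi_e(\alpha)$ and $\psi_e(\alpha)$ for the test $e$ at position $i$. Call $i$ \emph{exceptional} if
\begin{itemize}
\item for some $\alpha\in S_u$, it is the last position at which $\alpha$ is explained, or
\item for some $\alpha,\alpha'\in S_u$, we have $\sigma_i(\alpha)=\sigma_i(\alpha')$ and $c_i(\alpha)\ne c_i(\alpha')$.
\end{itemize}
By (L2), the symbol $\sigma_{i'}(\alpha)$ determines $c_i(\alpha)$ for every position $i$ before $i'$. Therefore each pair $\{\alpha,\alpha'\}$ accounts for at most one exceptional position. In total there are at most $k+\binom k2\le k^2$ of them, so a random position is exceptional with probability at most $\eps/10$.

\paragraph{Concluding the proof.}
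Consider a test $e$ at a non-exceptional position $i$ of a line that is not bad. Suppose that there is no decoding failure at $e$, and that $\pi_e^\oplus(S_u)\subseteq R_v$. Partition $S_u$ into classes according to $\sigma_i(\alpha)$. The value $c_i(\alpha)$ is constant on each class. Hence $\sum_{\alpha\in S_u}c_i(\alpha)$ equals the sum of $c_i(\alpha)$ over one representative $\alpha$ of each class of odd size.

Such a representative has $\sigma_i(\alpha)\in R_v$, so it is explained at $i$, by some $g\in\Lambda_{s_i}$. As $i$ is not exceptional, $\alpha$ is also explained at a later position $i'$, by some $h\in\Lambda_{s_{i'}}$. By (L2), the record $(i,i')$ of $W(h)_t$ equals $(\Enc(g)_\xi,c_i(\alpha))$. In particular $(i,i',h)$ is active, and
\[
\Enc(h_{\le r})_\xi=\Enc(g)_\xi,\qquad c_i(\alpha)=\rho_r(h)[p].
\]
Since (c) fails, $h_{\le r}=g$. Since (b) fails, $\rho_r(h)\in Z(g)\subseteq Z_{s_i}$, and so $\rho_r(h)\in Y_i$.

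It follows that $\sum_{\alpha\in S_u}c_i(\alpha)=z[p]$ for a $k$-sum $z$ from $Y_i$. Since (d) fails, the strategy does not $\eps$-win $e$. The four excluded events have total probability at most $\frac\eps{10}+\frac\eps5+\frac\eps5+\frac\eps{10}<\eps$.\qed

\section{Applications}
In this section we derive all of the hardness statements in Theorems~\ref{thm:three}--\ref{thm:3sat}.

\subsection{Proof of Theorem~\ref{thm:three} and of the Hardness in Theorem~\ref{thm:two}}
Apply Theorem~\ref{thm:outer} with $k=1$. Let each summary range over all tuples $(\tau_x,\sigma_{x,j},c_{x,j})_{x,j}$, and turn each test into the $3$-query constraint that the tuple is a label and the test is satisfied. If $\varphi$ is true then $\valA=1$. A strategy for this debate defines a $1$-strategy, with $S_u=\emptyset$ when the tuple is not a label. This $1$-strategy $\eps$-wins every satisfied test, because $\bias(0)=1$. So if $\varphi$ is false then $\valR\le\eps$, which proves Theorem~\ref{thm:three}.

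Each of these constraints is the conjunction of a constraint on $(u,v)$ and a constraint on $(u,y_e)$. Replace it by these two constraints, with half of the weight each. Perfect completeness is preserved, and in the soundness case the stochastic value is at most $(1+\eps)/2$.\qed

\subsection{Proof of Theorem~\ref{thm:four}}
We write Boolean values as $\pm1$ and start with E$4$-LIN. Let $\theta=\eps/2$, and choose $k_0$ with $(1-2\eps)^{k_0}\le\theta$. Apply Theorem~\ref{thm:outer} with error $\theta$ and set size $k_1=\lceil k_0/\theta^2\rceil$.

\paragraph{The construction.}
Replace each round variable $v$ by a table $G_v\colon\{\pm1\}^{\Sigma_A}\to\{\pm1\}$, each summary $u$ by two tables $F_u,F'_u\colon\{\pm1\}^{\Sigma_u}\to\{\pm1\}$, and each coin block by its $\beta$ bits. The order of play is unchanged. An equation is sampled by the following variant of the test in~\cite{Has}.
\begin{enumerate}
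\item Sample a test $e$, with summary $u$ and round variable $v$, and a uniform $o\in[\beta]$.
\item Sample uniform $f\in\{\pm1\}^{\Sigma_u}$ and $g\in\{\pm1\}^{\Sigma_A}$. Sample $\zeta\in\{\pm1\}^{\Sigma_u}$ with independent entries, each equal to $-1$ with probability $\eps$.
\item Define $f'(\alpha)=f(\alpha)\,g(\pi_e(\alpha))\,(-1)^{\psi_e(\alpha)_o}\,\zeta(\alpha)$, and output the equation
\[
F_u(f)\cdot F'_u(f')\cdot G_v(g)\cdot(-1)^{(y_e)_o}=1 .
\]
\end{enumerate}
Every equation has three distinct variables of the prover and one coin.

\paragraph{Completeness.}
Follow the strategy of Theorem~\ref{thm:outer}, and let each table evaluate its argument at the value of the variable it replaces. For all coins, the left-hand side of the equation is $\zeta(\alpha)$, where $\alpha$ is the label of $u$. Hence $\valA\ge1-\eps$.

\paragraph{Soundness.}
Fix a strategy. Given the coins and $e$, expanding the three tables in the Fourier basis shows that the expectation of the left-hand side is
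\begin{equation}\label{eq:fourier}
\sum_{S\subseteq\Sigma_u}\widehat{F_u}(S)\,\widehat{F'_u}(S)\,(1-2\eps)^{|S|}\;\widehat{G_v}\big(\pi_e^\oplus(S)\big)\;\bias\Big(y_e+\sum_{\alpha\in S}\psi_e(\alpha)\Big).
\end{equation}
Let $R_v$ be the union of all sets $R$ with $|R|\le k_0$ and $|\widehat{G_v}(R)|\ge\theta$. By Parseval's identity $|R_v|\le k_1$, and $R_v$ depends only on the coins that precede $v$. Given all of the coins, let $S_u$ be a set of at most $k_0$ labels that maximizes the probability of $\theta$-winning a random test with summary $u$. This defines a $k_1$-strategy.

The product of the last three factors in~\eqref{eq:fourier} has absolute value at most $1$. It exceeds $\theta$ in absolute value only if $|S|\le k_0$ and the sets $S,R_v$ together $\theta$-win $e$. Also, $\sum_S|\widehat{F_u}(S)\widehat{F'_u}(S)|\le1$ by Cauchy--Schwarz. So the expectation of~\eqref{eq:fourier} is at most $\theta$ plus the winning probability of our $k_1$-strategy. If $\varphi$ is false this is at most $2\theta$, and hence $\valR\le\frac12+\eps$.

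\paragraph{Longer equations and clauses.}
For $k>4$, put $k-4$ new variables of the prover at the start of the debate, and include them in every equation. Neither value changes, because making their product $-1$ has the same effect as negating all of the prover's other variables. Finally, replace each equation on $k$ variables by the $2^{k-1}$ clauses that forbid its violating assignments. A violated equation violates exactly one of these clauses, so a value $\omega$ becomes $1-2^{1-k}(1-\omega)$. This gives the statement for E$k$-SAT.\qed

\subsection{Proof of the Hardness in Theorems~\ref{thm:3lin} and~\ref{thm:3sat}}
Replace each equation $x_1x_2x_3y=1$ of the E$4$-LIN debate by $x_1x_2z=1$ and $zx_3y=1$, where $z$ is a new variable of the prover placed at the end. If the original equation holds, the prover can satisfy both new ones, and otherwise exactly one of them holds. So a value $\omega$ becomes $(1+\omega)/2$, and E$3$-LIN is $(1-\eps,\frac34+\eps)$-hard. Passing to clauses as above shows that E$3$-SAT is $(1-\eps,\frac{15}{16}+\eps)$-hard.\qed

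\section{Upper Bounds}
\subsection{Completing the Proof of Theorem~\ref{thm:two}}
Split the constraints of a $2$-query debate into the set $E_0$ of those that read no coin, and the set $E_1$ of the others. Consider the condition that some assignment satisfies all of $E_0$, and some strategy satisfies all of $E_1$ for all coins. It holds if either value is $1$. It implies $\valR\ge\valA\ge\frac12$, because one of the two sets has weight at least $\frac12$. Its first part is in $\NP$, so it remains to check the second part in polynomial time.

A constraint in $E_1$ has at most one variable of the prover, and those with none must be tautologies. Fix a variable $x$ of the prover. For a coin $y$, let $S_y(\sigma)$ be the set of values of $x$ that satisfy all constraints on $\{x,y\}$ when $y=\sigma$. If $y$ comes after $x$, replace each $S_y(\sigma)$ by $\bigcap_{\sigma'}S_y(\sigma')$. The prover can always set $x$ successfully if and only if $\bigcap_yS_y(\sigma_y)\ne\emptyset$ for every choice of values $(\sigma_y)_y$. To check this, go through the coins one at a time and maintain the family of attainable intersections, which has constant size.\qed

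\subsection{Online Rounding from Short Advice}
For the rest of the paper, let $\Psi$ be a $3$-query debate of size $n$ with $\pm1$-valued variables. We may assume that $n$ is large. Let $x(\cdot)$ be an optimal strategy for $\valR$, with the prover's variables $x_1,x_2,\ldots$ numbered in the order of play. For a constant $\lambda\in(0,\frac12)$, let $y'$ be obtained from $y$ by flipping each coin independently with probability $\lambda$. Since $y'$ is uniform and a constraint reads at most three coins,
\begin{equation}\label{eq:noise}
\E\big[\sat(x(y'),y)\big]\ge\valR(\Psi)-3\lambda .
\end{equation}
Define $\mu_i(y)=\E[x_i(y')\mid y]$ and $X_{ij}(y)=\E[x_i(y')x_j(y')\mid y]$. The matrix $X(y)$ is positive semidefinite, with unit diagonal.

\begin{lemma}\label{lem:advice}
There is a randomized algorithm that runs in time $n^{O(\log n)}$, takes an advice string of that length, and outputs numbers $\widetilde\mu_i,g_i$ using only the coins that precede $x_i$. For some advice string, the following holds for all but an $o(1)$ fraction of $y$. We have $|\widetilde\mu_i-\mu_i(y)|\le1/n$ for all $i$, and $g$ is a centered Gaussian vector whose covariance matrix is within $2/n$ of $X(y)$ in every entry.
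\end{lemma}

\begin{proof}
The Fourier coefficients of $\mu_i$ and $X_{ij}$ at a set $S$ are those of $x_i$ and $x_ix_j$, multiplied by $(1-2\lambda)^{|S|}$. Discard the coefficients with $|S|>C\log n/\lambda$, for a large constant $C$, and round the others to $n$ bits. The resulting polynomials $\widetilde\mu_i$ and $\widetilde X_{ij}=\widetilde X_{ji}$ have mean squared error at most $n^{-10}$, and they form the advice. They involve only the coins that precede $x_i$ and $x_{\max(i,j)}$, respectively. By Markov's inequality and a union bound, for all but an $O(n^{-2})$ fraction of $y$ all of the errors are at most $n^{-3}$. For such $y$, the matrix $\widetilde X(y)+\frac1n{\sf Id}$ has smallest eigenvalue at least $n^{-1}-n^{-2}>0$.

Let $VV^{\top}$ be the Cholesky decomposition of this matrix, with $V$ lower triangular, and let $g=V\gamma$ for a private standard Gaussian vector $\gamma$. The $i$th row of $V$ depends only on the leading $i\times i$ submatrix, which is known when $x_i$ is played. If this submatrix is not positive definite, or if the advice refers to a coin that has not been seen, the algorithm outputs zeros.
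\end{proof}

We will use $g_i$ only by taking the sign of a Gaussian with variance $1+o(1)$. Computing with polynomially many bits of precision therefore changes the moves with probability $o(1)$.

Both of the Merlin--Arthur protocols below work as follows. Merlin sends either a fixed assignment, or an advice string and the name of a rounding rule. Arthur estimates the value of the resulting randomized strategy by simulating it on random coins. Every message defines a legal strategy, whose value is at most $\valR(\Psi)$. It thus suffices to show that in the completeness case, some message gives a value that exceeds the soundness parameter by a constant.

\subsection{Completing the Proof of Theorem~\ref{thm:3lin}}
Suppose $\valR(\Psi)\ge1-\eps$, and let $\omega$ be the weight of the equations with three variables of the prover. We give two strategies, whose expected violated weights are at most $\frac{1-\omega}2+\eps$ and $\frac\omega2+O(\eps^{1/4})+o(1)$. One of them then has value at least $\frac34-O(\eps^{1/4})-o(1)$, which proves the theorem.

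\paragraph{A fixed assignment.}
Play $x(y^0)$ for an independent uniform $y^0$. An equation without coins is violated with the same probability as under the optimal strategy. An equation with a coin is violated with probability $\frac12$, and such equations have weight at most $1-\omega$. Fixing the best $y^0$ gives the first bound.

\paragraph{Online rounding.}
Take $\lambda=\eps$, and choose $\theta\in[0,\sqrt\eps]$ uniformly. Call $x_i$ \emph{rigid} if $|\mu_i(y)|>1-\theta$, and \emph{flexible} otherwise. Play $\sgn(\mu_i(y))$ for a rigid variable and $\sgn(g_i)$ for a flexible one. The actual strategy uses $\widetilde\mu_i$ in place of $\mu_i$. Since $\theta$ is random, this changes each move with probability $o(1)$.

Fix $y$ as in Lemma~\ref{lem:advice}, and an equation. It now reads $\prod_{i\in J}x_i=\chi$, for a sign $\chi$ and a set $J$ of size at most $3$. Let $q$ be the probability, over $y'$, that $x(y')$ violates it. By~\eqref{eq:noise}, the average of $q$ over the coins and the equations is at most $4\eps$. For a rigid variable, $x_i(y')$ differs from our move with probability at most $\sqrt\eps/2$. There are three cases.
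\begin{itemize}
\item {\bf No flexible variable in $J$.} If our moves violate the equation, then $q\ge1-\frac32\sqrt\eps\ge\frac12$. So this case contributes at most $2q$ to the probability of violation.
\item {\bf Two flexible variables $x_i,x_j$.} After substituting our move for the rigid variable, if there is one, the equation reads $x_ix_j=\chi'$. We have $\chi'X_{ij}(y)\ge1-2(q+\sqrt\eps)$. By Fact~\ref{fact:shep}, we violate the equation with probability at most $\sqrt{q+\sqrt\eps}+o(1)$.
\item {\bf One or three flexible variables.} Since $g$ and $-g$ have the same law, we violate the equation with probability $\frac12$. If $J=\{i\}$ then $1-|\mu_i|\le2q$, and if $J=\{i,j\}$ then $\big||\mu_i|-|\mu_j|\big|\le2q$. So when $|J|\le2$, this case occurs with probability at most $2q/\sqrt\eps$ over $\theta$.
\end{itemize}
By concavity of the square root, the expected violated weight is at most
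\[
\frac\omega2+\E\Big[2q+\sqrt{q+\sqrt\eps}+\frac{2q}{\sqrt\eps}\Big]+o(1)\le\frac\omega2+O(\eps^{1/4})+o(1),
\]
as required.\qed

\subsection{Completing the Proof of Theorem~\ref{thm:3sat}}
Suppose $\valR(\Psi)\ge0.998$, and let $\omega$ be the weight of the clauses with three variables of the prover. These clauses read no coin. So if $\omega\ge0.9$, some fixed assignment $x(y^0)$ has value at least $0.898$, and we are done. Assume that $\omega<0.9$, and take $\lambda=10^{-4}$.

Write $\sat(x,y)=p_0(y)+p_1(x,y)+p_2(x,y)+p_3(x)$, where $p_r$ is multilinear and homogeneous of degree $r$ in $x$. Then $\E p_0=\frac78$. For fixed $y$, a clause with $j$ variables of the prover has non-constant Fourier coefficients of absolute value at most $2^{-j}$. So the absolute values of the coefficients sum to at most $\frac38$ in $p_2$, and to at most $\frac\omega8$ in $p_3$. Let $a_r$ be the expectation of $p_r$ at $(x(y'),y)$. By~\eqref{eq:noise},
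\[
a_1+a_2\ge0.998-3\lambda-\tfrac78-\tfrac{0.9}8\ge\tfrac1{100},
\]
so one of $a_1,a_2$ is at least $\frac1{200}$.

\paragraph{The case $a_1\ge\frac1{200}$.}
Let $\rho=\frac1{200}$. Play the variables independently, giving $x_i$ the mean $\rho\widetilde\mu_i$, truncated to $[-1,1]$. The value is at least
\[
\tfrac78+\rho a_1-\tfrac38\rho^2-\tfrac18\rho^3-o(1)\ \ge\ \tfrac78+\tfrac1{80000}-o(1).
\]

\paragraph{The case $a_2\ge\frac1{200}$.}
We damp the correlations, in the spirit of~\cite{CW}. Let $\rho=\frac1{20}$, and play $\sgn(\sqrt\rho\,g_i+\sqrt{1-\rho}\,g'_i)$, where the $g_i'$ are fresh independent standard Gaussians. Given $y$, the law of the moves is invariant under negating all of them, so $p_1$ and $p_3$ have mean zero. By Fact~\ref{fact:shep}, the product of moves $i\ne j$ has mean $\frac2\pi\arcsin(\rho X_{ij}(y))+o(1)$. As $|\arcsin z-z|\le|z|^3$ on $[-1,1]$, the value is at least
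\[
\tfrac78+\tfrac2\pi\big(\rho a_2-\tfrac38\rho^3\big)-o(1)\ \ge\ \tfrac78+10^{-4}-o(1).
\]
In both cases the value exceeds $\frac78+10^{-5}$ by a constant.\qed

\end{document}
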